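\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Zbar}{\overline{\mathbb{Z}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\be}{\begin{enumerate}[{(}a{)}]}
\newcommand{\ee}{\end{enumerate}}
\let\le=\leqslant \let\ge=\geqslant

\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
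\newtheorem*{qna}{Question A}
\newtheorem*{qnb}{Question B}

\begin{document}

\title[Eigenforms modulo prime powers]{Eigenforms of fixed level are finite in number \\ modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the conjecture of Kiming, Rustom and Wiese that the normalised Hecke eigenforms of a fixed level prime to $p$ and of arbitrary weight have only finitely many reductions modulo each power of $p$. Along the way we show that the eigenvalues of a Hecke operator in all weights form a relatively compact subset of $\Cp$, and we prove a maximum principle for the action of the Iwasawa algebra of $\SL_2(\Zp)$ on Laurent series.
\end{abstract}
\subjclass[2020]{11F33, 11F85, 22E50}
\maketitle

\section{Introduction}

\subsection{Congruences between eigenforms}
Fix a prime $p$, an embedding $\overline{\Q}\hookrightarrow\overline{\Q}_p$ and an integer $N\ge1$ that is prime to $p$. By an \emph{eigenform} we mean a cusp form $f=\sum a_n(f)q^n$ on $\Gamma_1(N)$, of any weight, which has $a_1(f)=1$ and is an eigenvector for every Hecke operator $T_n$. Its coefficients lie in $\Zbar$.

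By a theorem of Serre, Tate and Jochnowitz \cite{Jo}, the eigenforms have only finitely many reductions modulo the maximal ideal of $\Zbar$. Kiming, Rustom and Wiese conjectured that the same is true modulo every power of $p$ \cite[Conjecture 1]{KRW}. This is not a statement about all Hecke eigenvectors with coefficients in $\Zbar/p^m$: Calegari and Emerton \cite[\S 3]{CE} observed that for $m=2$ a single weight can already contain infinitely many normalised ones. The problem is to control those which lift to eigenforms in characteristic zero.

\subsection{The main result}
In $\S\ref{PfA}$ we prove the conjecture, with no restriction on the prime $p$ or on the residual Galois representations.

\begin{thma}
For every $m\ge1$, the $q$-expansions of the eigenforms on $\Gamma_1(N)$ fall into finitely many congruence classes modulo $p^m\Zbar$.
\end{thma}

In \cite{KRW} one reduces modulo the ideal $\{v_p>m-1\}$, which contains $p^m\Zbar$. So Theorem A gives Conjecture 1 of that paper, and with it Conjectures 2 and 3. The last of these says that the characters of the $p$-adic Galois representations attached to the newforms of level $N$ have finitely many reductions modulo $p^m$. Another way to state Theorem A is that every eigenform is congruent modulo $p^m$ to an eigenform of the same level whose weight is bounded in terms of $N$, $p$ and $m$.

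For $N=1$ and $p=2$, finiteness modulo $8$ is due to Hatada \cite{Ha} and finiteness modulo $128$ to Rustom \cite{Ru}. For general $N$ and $p$, Calegari and Emerton \cite[Theorem 2.2]{CE} obtained finiteness of the coefficients of index prime to $p$ modulo $p^\kappa$, for some small rational $\kappa>0$ depending on $N$ and $p$; see also Pan \cite{Pan} for related analyticity properties of Hecke operators. Kiming, Rustom and Wiese, with an argument due to Calegari, showed for $p\ge5$ that each eigenform is congruent modulo $p^m$ to a form of bounded weight, which need not be an eigenform in characteristic zero. They also showed that their conjecture would follow if the degrees over $\Qp$ of the coefficient fields were bounded, as in Buzzard's question \cite[Question 4.4]{Bu2}. Our proof neither uses nor gives such a bound. As far as we know, the conjecture had not been proved for any pair $(N,p)$.

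\subsection{Two further results}\label{Further}
Theorem A follows quickly from the next statement, which is proved in $\S\ref{PfB}$.

\begin{thmb}
For every $n\ge1$, the numbers $a_n(f)$, as $f$ runs over the eigenforms on $\Gamma_1(N)$, form a relatively compact subset of $\Cp$.
\end{thmb}

A sequence of Hecke eigenvalues with no convergent subsequence gives rise to a point $c$ which lies in a valued extension $\Omega$ of $\Cp$ but not in $\Cp$. We show that no such point belongs to the spectrum of the Hecke operator on cohomology with coefficients in $\cO_\xi$, the ring of Laurent series that converge on the circle $|x|=p^\xi$. Here $0<\xi<1$, so that $\xi$ runs along an edge of the Bruhat--Tits tree, and the Iwahori subgroup of $G=\SL_2(\Zp)$ acts on $\cO_\xi$ with a $p$-adic weight $k$. The main step is the following local result, whose notation is explained in $\S\ref{Iwahori}$ and $\S\ref{Induced}$.

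\begin{thmc}
Let $A\in M_r(\Zp[[G]])$, let $c\in\Omega$, and let $k$ be a weight whose image in $\Zp$ is not a non-negative integer. If $A-c$ is invertible on $(\Ind\cO_\xi(k,0))^r$, then it is invertible on $(\Ind\cO_{\xi'}(k,0))^r$ whenever $0<\xi'<\xi$.
\end{thmc}

For a Hecke operator away from $p$, Theorem C can be applied at both ends of the edge, so invertibility at one radius implies invertibility at all of them. Invertibility on a long interval of radii in turn lets us move $c$ by a step of a definite size (Proposition \ref{Step}). Finitely many such steps lead from the region $|c|>1$ to any $c$ outside $\Cp$.

Several ingredients have precedents. Treating all weights at once through group cohomology goes back to \cite{Ha} and \cite{CE}, and Iwasawa algebras are used to study growing weight in, for example, \cite{Fu}. The modules $\cO_\xi$ are versions for annuli of Stevens' coefficient modules \cite{PS}. Proposition \ref{Step} borrows the patching of local inverses from the theory of lattice Schr\"odinger operators \cite{Bo}. Proposition \ref{Vertex} is a quantitative relative of the observation of Buzzard and Calegari \cite{BC} that a form killed by $U_p$ cannot overconverge very far.

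\subsection{Open questions}
We use both vertices of an edge of the tree, and they do not play symmetric roles when there is deep level structure at $p$.

\begin{qna}
Does Theorem A hold when $N$ is divisible by an arbitrary power of $p$?
\end{qna}

Our proof ends with a compactness argument and is not effective.

\begin{qnb}
How fast does the number of eigenforms modulo $p^m$ grow with $m$?
\end{qnb}

\section{Generalities on operators on Laurent series}

\subsection{Laurent series}\label{Laurent}
Let $\Omega$ be a complete valued field containing $\Cp$, with $|p|=1/p$. For $0<\xi<1$ let $\cO_\xi$ be the algebra of series $f=\sum_{n\in\Z}f_nx^n$ over $\Omega$ such that $|f_n|p^{\xi n}\to0$ as $n\to\pm\infty$. It is complete for the multiplicative norm $\|f\|_\xi=\max|f_n|p^{\xi n}$. A series is a unit if and only if it has a \emph{dominant term}, that is, a term whose norm is strictly larger than that of every other term.

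We give $\cO_\xi^d$ the maximum norm. A \emph{basis vector of degree $n$} is $x^n$ times a standard basis vector of $\Omega^d$. A bounded operator $B$ on $\cO_\xi^d$ has a \emph{matrix}, with blocks $B(m,n)\in M_d(\Omega)$ defined by $B(x^nv)=\sum_mx^mB(m,n)v$ for $v\in\Omega^d$. Writing $|B(m,n)|$ for the largest absolute value of an entry, we have
\begin{equation}\label{norm}
\|B\|_\xi=\sup_{m,n\in\Z}|B(m,n)|\,p^{\xi(m-n)}.
\end{equation}
If $B$ is invertible and $\|B'-B\|_\xi<1/\|B^{-1}\|_\xi$, then the geometric series shows that $B'$ is invertible and that its inverse has the same norm as $B^{-1}$. We will use this without comment.

\begin{lem}
Let $B$ be a bounded operator on $\cO_\xi^d$. Suppose that for every basis vector $y$ there is $f\in\cO_\xi^d$ with $\|f\|_\xi\le C\|y\|_\xi$ and $\|Bf-y\|_\xi\le\frac12\|y\|_\xi$. Then $B$ has a right inverse of norm at most $C$.
\end{lem}
\begin{proof}
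The assignment $y\mapsto f$ extends to an operator $S$ with $\|S\|_\xi\le C$ and $\|BS-1\|_\xi\le\frac12$. Take $S(BS)^{-1}$.
\end{proof}

\subsection{The action of the Iwahori subgroup}\label{Iwahori}
A matrix $g=\mat\alpha\beta\gamma\delta$ acts on polynomials in $X$ and $Y$ from the left, by $gX=\alpha X+\gamma Y$ and $gY=\beta X+\delta Y$. For an integer $k\ge0$ let $V_k$ be the space of homogeneous polynomials of degree $k$ over $\Omega$. Let $G=\SL_2(\Zp)$, and let $I\subset G$ be the subgroup defined by $\gamma\in p\Zp$.

We call the integers $P=(p-1)p^h$ with $h\ge1$ \emph{periods}, and we call the elements of the compact ring $\cW=\varprojlim_P\Z/P\Z$ \emph{weights}. The positive integers are dense in $\cW$, and there is a natural map $\cW\to\Zp$. For $g\in I$ put
\[u_g=\alpha+\gamma x,\qquad v_g=\delta+\beta x^{-1}.\]
Then $\|u_g^{p-1}-1\|_\xi\le p^{\xi-1}$ and $\|v_g^{p-1}-1\|_\xi\le p^{-\xi}$. Hence $u_g^P$ and $v_g^P$ tend to $1$ as the period $P$ grows, uniformly for $g\in I$ and for $\xi$ in a compact subset of $(0,1)$. So $u_g^a$ and $v_g^a$ are defined for all $a\in\cW$, and for $a,b\in\cW$ we may define an operator of norm one on $\cO_\xi$ by
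\[\pi_{a,b}(g)\,x^n=u_g^{a-n}v_g^{b+n}x^n .\]
It depends continuously on $(g,a,b)$ in the operator norm. When $a,b\in\Z$, this is the action of $g$ by substitution on the expressions $X^aY^bf(Y/X)$. By continuity $\pi_{a,b}$ is an action of $I$ for all $a,b\in\cW$, and it extends to the Iwasawa algebra $\Zp[[I]]$. We denote the resulting module by $\cO_\xi(a,b)$. For an integer $k\ge0$, the map $X^{k-n}Y^n\mapsto x^n$ identifies $V_k$ with a submodule of $\cO_\xi(k,0)$.

For $A\in M_d(\Zp[[I]])$, let $A_{a,b}$ be the operator by which $A$ acts on $\cO_\xi(a,b)^d$, and write $A_k=A_{k,0}$. The matrix of $A_{a,b}$ has entries in $\Zp$ and does not depend on $\xi$, and $\|A_{a,b}\|_\xi\le1$. The map $(a,b)\mapsto A_{a,b}$ is uniformly continuous for $\|\cdot\|_\xi$, uniformly for $\xi$ in a compact set. Finally,
\begin{equation}\label{shift}
x^{-j}A_{a,b}\,x^j=A_{a-j,b+j}\quad\text{for all}\quad j\in\Z.
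\end{equation}

\subsection{Periodic approximation}\label{Periodic}
Let $P$ be a period and let $W$ be a set of $P$ consecutive integers. Let $A^W_{a,b}$ be the operator which commutes with $x^P$ and agrees with $A_{a,b}$ on the basis vectors whose degrees lie in $W$. It has norm at most $1$, and by \eqref{shift}
\begin{equation}\label{approx}
\|A^W_{a,b}-A_{a,b}\|_\xi\to0\quad\text{as}\quad P\to\infty,
\end{equation}
uniformly in $W$ and for $\xi$ in a compact set. The module $\cO_\xi^d$ is free of rank $dP$ over the subalgebra of series in $x^P$. So we may view $A^W_{a,b}$ as a $dP\times dP$ matrix of series in $x^P$, and speak of its determinant and adjugate. These series have coefficients in $\Zp$ and converge for all $\xi\in(0,1)$.

\begin{lem}
Let $c\in\Omega$, and suppose that $A_{a,b}-c$ is surjective on $\cO_\xi^d$. Then there is a constant $C$ with the following property. For all $\xi'$ close enough to $\xi$ and all $a',b'\in\cW$ with $a'+b'$ close enough to $a+b$, the operator $A_{a',b'}-c$ is invertible on $\cO_{\xi'}^d$, its inverse has norm at most $C$, and the matrix of the inverse does not depend on $\xi'$.
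\end{lem}
\begin{proof}
By the open mapping theorem there is $C_0$ such that every $y$ has a preimage of norm at most $C_0\|y\|_\xi$. Let $U\subset(0,1)$ be a compact neighbourhood of $\xi$. Choose $W$ with $\|A^W_{a,b}-A_{a,b}\|_{\xi'}<1/(2C_0)$ for all $\xi'\in U$. By Lemma \ref{Laurent}, $B=A^W_{a,b}-c$ has a right inverse of norm at most $C_0$ on $\cO_\xi^d$. A surjective square matrix over a commutative ring is invertible, so $\det B$ has a dominant term at $\xi$ and $\|B^{-1}\|_\xi\le C_0$.

After shrinking $U$, the same term of $\det B$ is dominant throughout $U$. By Cramer's rule, $B$ is then invertible at each $\xi'\in U$, the matrix of $B^{-1}$ is independent of $\xi'$, and $\|B^{-1}\|_{\xi'}$ is continuous in $\xi'$. We may therefore assume that $\|B^{-1}\|_{\xi'}\le2C_0$ on $U$. If $(a',b')$ is close to $(a,b)$, then $\|A_{a',b'}-c-B\|_{\xi'}<1/(2C_0)$ on $U$. So the conclusion holds for $(a',b')$ with $C=2C_0$. By \eqref{shift} it also holds for $(a'-j,b'+j)$ for every $j\in\Z$. Since $\Z$ is dense in $\cW$, every pair whose sum is close enough to $a+b$ has this form.
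\end{proof}

\begin{defn}
For $k\in\cW$ and $c\in\Omega$, let $J(A,k,c)$ be the set of $\xi\in(0,1)$ such that $A_k-c$ is invertible on $\cO_\xi^d$.
\end{defn}

By the lemma, $J(A,k,c)$ is open, and the matrix of $(A_k-c)^{-1}$ is constant on each of its connected components. We obtain the same set if we ask only for surjectivity, or if we replace $A_k$ by any $A_{a,b}$ with $a+b=k$. Moreover $\xi\in J(A,k,c)$ if and only if, for some $W$, the determinant of $A_k^W-c$ has a dominant term at $\xi$ and $\|A_k^W-A_k\|_\xi\,\|(A_k^W-c)^{-1}\|_\xi<1$. So $J(A,k,c)$ does not change when $\Omega$ is enlarged.

\subsection{Moving the spectral parameter}\label{Step}
The point of the next result is that the size $\sigma$ of the step depends only on $d$, and not on the norm of any inverse.

\begin{prop}
Let $\sigma=p^{1/(64d)}$, and let $c,c'\in\Omega$ satisfy
\[\sigma^{-1}|c-\alpha|\le|c'-\alpha|\le\sigma|c-\alpha|\quad\text{for all}\quad\alpha\in\Cp.\]
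If $[\frac14,\frac34]\subset J(A,k,c)$, then $\frac12\in J(A,k,c')$.
\end{prop}
\begin{proof}
By Lemma \ref{Periodic} there is $C$ with $\|(A_k-c)^{-1}\|_\xi\le C$ for all $\xi\in[\frac14,\frac34]$. By \eqref{approx} we can fix a period $P$ such that the same bound holds for $(A_k^W-c)^{-1}$ for every set $W$ of $P$ consecutive integers, and such that $Cp^{-P/32}\le\frac12$.

Let $t$ be a variable. In the determinant of $A_k^W-t$, and in each entry of its adjugate, the coefficient of each power of $x^P$ is a polynomial $F\in\Qp[t]$ of degree at most $dP$. Factorising $F$ over $\Cp$, we see that
\begin{equation}\label{lip}
p^{-P/64}|F(c)|\le|F(c')|\le p^{P/64}|F(c)|.
\end{equation}
The series $\det(A_k^W-c)$ has a dominant term at each $\xi\in[\frac14,\frac34]$, and by connectedness it is always the same term. Its exponents are multiples of $P$. So for $\xi\in[\frac38,\frac58]$ this term exceeds every other term by a factor of at least $p^{P/8}$. By \eqref{lip}, the corresponding term of $\det(A_k^W-c')$ is dominant on $[\frac38,\frac58]$. Hence $A_k^W-c'$ is invertible there, the matrix of its inverse is independent of $\xi$, and Cramer's rule together with \eqref{lip} gives
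\[\|(A_k^W-c')^{-1}\|_\xi\le Cp^{P/32}\quad\text{for all}\quad\xi\in[\tfrac38,\tfrac58].\]

Now let $y$ be a basis vector of degree $n$. Choose $W$ to contain all integers $m$ with $n-P/2<m<n+P/2$, and put $f=(A_k^W-c')^{-1}y$. Let $f'$ be the part of $f$ in degrees outside $W$. The last bound, used at $\xi=\frac38$ for the degrees below $n$ and at $\xi=\frac58$ for those above $n$, gives
\[\|f'\|_{1/2}\le Cp^{P/32}p^{-P/16}\|y\|_{1/2}\le\tfrac12\|y\|_{1/2}.\]
Since $(A_k-c')f-y=(A_k-A_k^W)f'$ and $\|f\|_{1/2}\le Cp^{P/32}\|y\|_{1/2}$, Lemma \ref{Laurent} shows that $A_k-c'$ is surjective on $\cO_{1/2}^d$.
\end{proof}

\section{Invertibility propagates towards the vertex}

\subsection{Induced modules}\label{Induced}
Fix a set $S$ of representatives for the $p+1$ cosets in $G/I$. For a $\Zp[[I]]$-module $V$ put
\[\Ind V=\Zp[[G]]\otimes_{\Zp[[I]]}V=\bigoplus_{s\in S}s\otimes V.\]
A matrix $A\in M_r(\Zp[[G]])$ acts on $(\Ind V)^r=V^d$, where $d=(p+1)r$, through a matrix in $M_d(\Zp[[I]])$ that does not depend on $V$. We denote this matrix by $A$ too, so that $A_k$ and $J(A,k,c)$ are defined. Throughout this section $A$ is of this kind.

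For an integer $k\ge0$ the whole of $G$ acts on $V_k$, so there are $\Zp[[G]]$-linear maps
\begin{equation}\label{trace}
\Ind V_k\twoheadrightarrow V_k,\quad s\otimes v\mapsto sv,\qquad\text{and}\qquad V_k\hookrightarrow\Ind V_k,\quad v\mapsto\sum_{s\in S}s\otimes s^{-1}v.
\end{equation}

\begin{defn}
A weight $k\in\cW$ is \emph{generic} if its image in $\Zp$ is not a non-negative integer. An integer $L\ge1$ is \emph{good} for $k$ if $|\binom km|\ge1/L$ for $0\le m\le L$, where the binomial coefficient is formed with the image of $k$ in $\Zp$.
\end{defn}

\begin{lem}
If $k$ is generic, then infinitely many integers are good for $k$.
\end{lem}
\begin{proof}
The image of $k$ in $\Zp$ has infinitely many non-zero digits in base $p$. Suppose that the digit of $p^j$ is non-zero. Subtracting an integer $0\le m\le p^j$ from $k$ then involves at most $j$ borrows. By Kummer's theorem, which extends to $\Zp$ by continuity, $|\binom km|\ge p^{-j}$. So $p^j$ is good.
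\end{proof}

Once $L$ is given, we write $\bar n=\min(\max(n,0),L)$ for $n\in\Z$.

\subsection{An estimate in low degrees}\label{Vertex}
Let $\xi\in J(A,k,c)$ and let $R=(A_k-c)^{-1}$. By \eqref{norm} we have $|R(m,n)|\le\|R\|_\xi\,p^{\xi(n-m)}$. The maps \eqref{trace} allow us to improve this when $m$ is much smaller than $n$.

\begin{prop}
\be
\item $R(m,n)=0$ whenever $m<0\le n$.
\item There is a constant $C_1$ such that for every $L$ that is good for $k$,
\[|R(m,n)|\le C_1L\,p^{\xi(n-\bar n/(p+1))}\quad\text{for all}\quad m,n\ge0.\]
\ee
\end{prop}
\begin{proof}
Fix $n\ge0$. Let $k'\ge n$ be an integer close to $k$ in $\cW$, and put $R'=(A_{k'}-c)^{-1}$. By Lemma \ref{Periodic}, $\|R'\|_\xi\le C$ for a constant $C$ independent of $k'$ and $n$. Hence $R'\to R$ as $k'\to k$, and it is enough to prove both assertions for $R'$.

(a) The finite dimensional subspace $(\Ind V_{k'})^r$ is spanned by the basis vectors of degrees $0,\dots,k'$. It is stable under $A_{k'}-c$, and therefore under $R'$.

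(b) Fix a good $L$. We may assume that $k'\ge L$ and that $L$ is good for $k'$. Let $y$ be a basis vector of degree $n$ and put $f=R'y$, so that $\|f\|_\xi\le Cp^{\xi n}$. We must bound the coefficients of $f$.

Let $\Theta$ be the composite of the two maps \eqref{trace}, acting on each factor of $(\Ind V_{k'})^r$. It commutes with $A_{k'}$ and hence with $R'$. The vector $\Theta y$ has coefficients in $\Zp$ and degree at most $k'$, so
\begin{equation}\label{top}
\|\Theta f\|_\xi=\|R'\Theta y\|_\xi\le Cp^{\xi k'}.
\end{equation}
The matrices $h_i=\mat i{-1}10$ for $0\le i<p$ represent the non-trivial cosets in $G/I$. Fix $s\in S$, and write one of the $r$ components of $f$ as
\[s\otimes f_\infty+\sum_{i=0}^{p-1}sh_i\otimes f_i,\qquad f_i=\sum_{j=0}^{k'}f_{i,j}X^{k'-j}Y^j.\]
The polynomials $f_\infty$ and $f_i$ are obtained from coordinates of $f$ by applying elements of $I$. On $V_{k'}$ such elements preserve both $\|\cdot\|_\xi$ and the largest absolute value of a coefficient. In particular
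\begin{equation}\label{fij}
|f_{i,j}|\le Cp^{\xi(n-j)}.
\end{equation}
Since $s$ is arbitrary, it will be enough to bound the $f_{i,j}$ for $0\le i<p$.

The coordinate of $\Theta f$ at $s$ is $f_\infty+\sum_ih_if_i$. So \eqref{top} gives $\|\sum_ih_if_i\|_\xi\le Cp^{\xi k'}$, which means that the coefficient of $X^mY^{k'-m}$ in $\sum_ih_if_i$ has absolute value at most $Cp^{\xi m}$. As $h_iX=iX+Y$ and $h_iY=-X$, this coefficient equals
\[\sum_{i}\sum_{j\le m}(-1)^jf_{i,j}\binom{k'-j}{m-j}i^{m-j}=\binom{k'}m\sum_i\sum_{j\le m}z_{i,j}\binom mj i^{m-j},\]
where $z_{i,j}=(-1)^jf_{i,j}/\binom{k'}j$. Define $\phi_m\in\Omega$ by
\[\sum_{m\ge0}\phi_mt^m=\sum_{i=0}^{p-1}\sum_{j=0}^Lz_{i,j}\frac{t^j}{(1-it)^{j+1}}.\]
Because $L$ is good, we have shown that
\begin{equation}\label{two}
|\phi_m|\le CLp^{\xi m}\quad\text{and}\quad|z_{i,j}|\le CLp^{\xi(n-j)}\quad\text{for}\quad0\le m,j\le L.
\end{equation}

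Let $Z$ be the maximum of the $|z_{i,j}|$ with $j\le L$. We claim that
\begin{equation}\label{Z}
Z\le pCL\,p^{\xi(n-\bar n/(p+1))}.
\end{equation}
We may assume that $Z>0$. Let $j_0$ be the largest $j$ at which the maximum is attained. If $j_0+1\ge\bar n/(p+1)$, then \eqref{Z} follows from the second bound in \eqref{two}. So suppose that $j_0+1<\bar n/(p+1)$.

Divide $\sum\phi_mt^m$ by an element of absolute value $Z$ and reduce to the residue field of $\Omega$. The functions $t^j/(1-it)^{j+1}$ remain linearly independent there: for $i=0$ they are the powers of $t$, and for $i\ne0$ they have a pole of order $j+1$ at $1/i$ and no other pole. The reduction is therefore a non-zero rational function. It can be written with denominator $\prod_{i\ne0}(1-it)^{j_0+1}$ and a numerator of degree less than $p(j_0+1)$. Its order of vanishing $m_0$ at $t=0$ thus satisfies
\[m_0<p(j_0+1)<\frac{p\bar n}{p+1}\le\min\Big(L,\;n-\frac{\bar n}{p+1}\Big).\]
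Since $|\phi_{m_0}|=Z$, the first bound in \eqref{two} now gives \eqref{Z}.

Finally $|f_{i,j}|\le Z$ for $j\le L$, and $|f_{i,j}|\le Cp^{\xi(n-L)}$ for $j>L$ by \eqref{fij}. So we may take $C_1=pC$.
\end{proof}

\subsection{Derivatives along the diagonals}\label{Derivs}
Proposition \ref{Vertex} only helps for entries $R(m,n)$ with $m$ near the origin. To reach the other entries we will regard each diagonal of $R$ as a $p$-adic analytic function, and for this we need to estimate its derivatives.

Fix a connected component $J_0$ of $J(A,k,c)$ and a point $\xi_0\in J_0$. Let $R$ be the matrix of $(A_k-c)^{-1}$ on $J_0$, and put $C_0=\max(1,\|R\|_{\xi_0})$. Fix a period $P$ so large that
\[\|(v_g/u_g)^P-1\|_{\xi_0}\le p^{-2}/C_0\quad\text{for all}\quad g\in I.\]
The series $\Lambda_g=\log\big((v_g/u_g)^P\big)$ converges in $\cO_\xi$ for every $\xi\in(0,1)$, uniformly in $g$. For $i\ge0$ let $A^{(i)}$ be the operator obtained by integrating the continuous function $g\mapsto\Lambda_g^i\pi_{k,0}(g)/i!$ against the entries of $A\in M_d(\Zp[[I]])$, viewed as measures on $I$. It is bounded on $\cO_\xi^d$ for \emph{every} $\xi\in(0,1)$, and $\|A^{(i)}\|_{\xi_0}\le(pC_0)^{-i}$. Define
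\[R^{(0)}=R,\qquad R^{(i)}=-\sum_{j=1}^iRA^{(j)}R^{(i-j)}\quad\text{for}\quad i\ge1.\]

\begin{lem}
\be
\item We have $\|R^{(i)}\|_{\xi_0}\le C_0p^{-i}$, and
\[R(m+Pz,n+Pz)=\sum_{i\ge0}R^{(i)}(m,n)z^i\quad\text{for all}\quad m,n,z\in\Z.\]
\item Let $K\ge1$, let $\xi\in J_0$ and put $\tau=\xi/(2(p+1)^K)$. There is a constant $C_2$ such that for every $L$ that is good for $k$,
\[|R^{(i)}(m,n)|\le C_2L^Kp^{\xi(n-m)-\tau L}\quad\text{whenever}\quad i<K,\ m\le0,\ n\ge L.\]
\ee
\end{lem}
\begin{proof}
(a) The bound follows by induction on $i$. We have $\pi_{k-Pz,Pz}(g)=\exp(z\Lambda_g)\pi_{k,0}(g)$ on $\cO_{\xi_0}$, so $x^{-Pz}A_kx^{Pz}=\sum_iA^{(i)}z^i$ by \eqref{shift}. Subtracting $c$ and inverting gives $x^{-Pz}Rx^{Pz}=\sum_iR^{(i)}z^i$.

(b) In this proof all constants are independent of $L$. For $0\le s\le\xi/2$ put $\omega_s(n)=\xi n-s\bar n$. Say that a matrix $B$ has \emph{type $(s,s')$ with bound $b$} if
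\[|B(m,n)|\le b\,p^{\omega_s(n)-\omega_{s'}(m)}\quad\text{for all}\quad m,n\in\Z.\]
If $B$ has type $(s,s')$ and $B'$ has type $(s',s'')$, then $B'B$ has type $(s,s'')$, and the bounds multiply.

The slopes of $\omega_s$ lie between $\xi/2$ and $\xi$, and $A^{(j)}$ is bounded at both $\xi/2$ and $\xi$. So $A^{(j)}$ has type $(s,s)$ with a constant bound.

Next, if $(p+1)s\le\xi/2$, then $R$ has type $(s,(p+1)s)$ with bound $CL$ for a constant $C$. In other words,
\[|R(m,n)|\le CL\,p^{\xi(n-m)-s(\bar n-(p+1)\bar m)}.\]
If $\bar n\le(p+1)\bar m$, this follows from \eqref{norm}. Otherwise $n>0$ and $m<L$. If $m<0$, then $R(m,n)=0$ by Proposition \ref{Vertex}(a). If $m\ge0$, then $\bar m=m$, and Proposition \ref{Vertex}(b) is the displayed inequality with $s$ replaced by the larger number $\xi/(p+1)$.

For $i<K$, the operator $R^{(i)}$ is a signed sum of products $RA^{(j_1)}R\cdots A^{(j_l)}R$ with $l<K$ and all $j_\nu<K$. Such a product has type $(\tau,(p+1)^{l+1}\tau)$, with bound a constant times $L^K$. It remains to note that $\omega_\tau(n)=\xi n-\tau L$ for $n\ge L$, and that $\omega_s(m)=\xi m$ for $m\le0$.
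\end{proof}

\subsection{A Schwarz lemma}\label{Schwarz}
The following estimate is of a kind familiar from $p$-adic transcendence theory. We include the short proof.

\begin{lem}
Let $F$ be an element of the Tate algebra $\Omega\langle z\rangle$, with Gauss norm $\|F\|$, and let $K,Q\ge1$. Suppose that the first $K$ Taylor coefficients of $F$ at each of the points $0,1,\dots,Q-1$ have absolute value at most $\epsilon$. Then
\[|F(z)|\le\max\big(p^{-K\lfloor Q/p\rfloor}\|F\|,\;Q^K\epsilon\big)\quad\text{for all}\quad z\in\Z.\]
\end{lem}
\begin{proof}
Let $\Pi=z(z-1)\cdots(z-Q+1)$. By Weierstrass division, $F=\Pi^KF_1+H$ with $\|F_1\|\le\|F\|$ and $H$ a polynomial of degree less than $KQ$. On $\Z$ we have $|\Pi|\le|Q!|\le p^{-\lfloor Q/p\rfloor}$, so it remains to bound $H$.

For $0\le j<Q$ let $l_j(z)=\prod_{i\ne j}\big(1+\frac{z-j}{j-i}\big)$, where $0\le i<Q$. This is the Lagrange polynomial $\pm\binom zj\binom{z-j-1}{Q-j-1}$, so it takes integer values on $\Z$. Let $H_j$ be the Taylor polynomial of degree less than $K$ of $F/l_j^K$ at $j$. Then $H=\sum_jl_j^KH_j$, because both sides have degree less than $KQ$ and agree with $F$ to order $K$ at each $j$. Each $j-i$ has $p$-adic absolute value at least $1/Q$. So the coefficient of $(z-j)^\nu$ in $l_j^{-K}$ has absolute value at most $Q^\nu$, and $|H_j|\le Q^K\epsilon$ on $\Z$.
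\end{proof}

\subsection{Proof of Theorem C}\label{PfC}
Let $k$ be generic and let $J_0=(\lambda,\mu)$ be a connected component of $J(A,k,c)$. We must show that $\lambda=0$. Suppose instead that $\lambda>0$. We will prove that $\lambda\in J(A,k,c)$, which is a contradiction.

Choose $\xi_0$, $C_0$ and $P$ as in $\S\ref{Derivs}$, and put $K=4pP$. With $K$ now fixed, we can choose $\xi\in J_0$ so close to $\lambda$, and then $\eta>0$ so small, that
\begin{equation}\label{choice}
\xi-\tau/4<\lambda-\eta,\qquad2\xi<3\lambda,\qquad\xi-\lambda<(1-\lambda)/4,
\end{equation}
where $\tau=\xi/(2(p+1)^K)$. Let $L$ be a large integer that is good for $k$; such integers exist by Lemma \ref{Induced}. We claim that
\begin{equation}\label{gain}
|R(n-M,n)|\le p^{(\lambda-\eta)M}\quad\text{for all}\quad n\in\Z\quad\text{and}\quad2L\le M\le4L.
\end{equation}

Fix $M$, and fix $n_0$ with $L\le n_0<L+P$. Let $F(z)$ be an entry of $\sum_iR^{(i)}(n_0-M,n_0)z^i$. By Lemma \ref{Derivs}(a), $F\in\Omega\langle z\rangle$ and $\|F\|\le C_0p^{4L}$. An element of $\Omega\langle z\rangle$ is determined by its values on $\Z$. So the same lemma shows that the Taylor coefficients of $F$ at an integer $z$ are entries of the blocks $R^{(i)}(n-M,n)$, where $n=n_0+Pz$. Put $Q=\lfloor L/P\rfloor$. If $0\le z<Q$, then $L\le n\le2L$ and hence $n-M\le0$, so Lemma \ref{Derivs}(b) applies. Since $K\lfloor Q/p\rfloor\ge4L-K$, Lemma \ref{Schwarz} gives
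\[|R(n-M,n)|\le\max\big(C_0p^K,\;C_2L^{2K}p^{\xi M-\tau L}\big)\]
for all $n\equiv n_0\bmod P$, and so for all $n\in\Z$. As $\tau L\ge\tau M/4$, the first inequality in \eqref{choice} yields \eqref{gain} when $L$ is large enough.

Now let $R^\flat$ be the matrix obtained from $R$ by replacing $R(m,n)$ by zero whenever $n-m>3L$. Because $\lambda<\xi$, it defines a bounded operator on $\cO_\lambda^d$. Put $B=A_k-c$ and
\[E=BR^\flat-1=-B(R-R^\flat).\]
We will show that $\|E\|_\lambda<1$. Since $A_k$ has norm at most $1$ at every point of $(0,1)$, we have $|B(m,m')|\le\max(1,|c|)$ for all $m,m'$, and $|B(m,m')|\le p^{m'-m}$ for $m>m'$. Fix $m$ and $n$, and write $M'=n-m$. Below, $C$ denotes constants independent of $L$, $m$ and $n$.

If $M'>3L$, then $E(m,n)=\sum_{M\le3L}B(m,n-M)R(n-M,n)$. We use \eqref{norm} for $M<2L$ and \eqref{gain} for $2L\le M\le3L$, and obtain
\[|E(m,n)|p^{-\lambda M'}\le C\max\big(p^{(2\xi-3\lambda)L},\;p^{-3\eta L}\big).\]
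If $M'\le3L$, then $E(m,n)=-\sum_{M>3L}B(m,n-M)R(n-M,n)$, so
\[|E(m,n)|p^{-\lambda M'}\le\sup_{M>3L}\;p^{-(1-\lambda)(M-M')}\,|R(n-M,n)|\,p^{-\lambda M}.\]
The terms with $M\le4L$ are at most $p^{-3\eta L}$ by \eqref{gain}. If $M>4L$, then $M-M'\ge M/4$, and the term is at most $Cp^{(\xi-\lambda-(1-\lambda)/4)M}$.

By \eqref{choice} all these bounds tend to zero as $L\to\infty$. So $\|E\|_\lambda<1$ for a large good $L$. Then $B$ is surjective on $\cO_\lambda^d$, and $\lambda\in J(A,k,c)$ by Lemma \ref{Periodic}. \qed

\section{Compactness of the set of Hecke eigenvalues}

\subsection{Hecke operators on cocycles}\label{Cocycles}
Let $\Gamma$ be a subgroup of finite index in $\SL_2(\Z)$. Let $\Sigma=\bigsqcup_{i=1}^Dg_i\Gamma$ be a subset of $\GL_2(\Q)$ with $\Gamma\Sigma=\Sigma$, and let $V$ be a module for the monoid generated by $\Gamma$ and $\Sigma$. The Hecke operator $T$ of $\Sigma$ on $H^1(\Gamma,V)$ is given on cocycles by
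\begin{equation}\label{hecke}
(T\varphi)(\gamma)=\sum_{i=1}^Dg_i\,\varphi(g_i^{-1}\gamma g_{i'}),
\end{equation}
where $i'$ is the index for which $g_i^{-1}\gamma g_{i'}\in\Gamma$. The induced map on cohomology does not depend on the choice of the $g_i$; see \cite[\S 8.3]{Sh}.

Let $\gamma_1,\dots,\gamma_r$ generate $\Gamma$. Evaluation at the $\gamma_j$ embeds the space of cocycles in $V^r$, and the coboundaries become the image of
\[\partial:V\to V^r,\qquad v\mapsto((\gamma_j-1)v)_j.\]
By the cocycle relation, each value $\varphi(\gamma)$ is a fixed $\Z[\Gamma]$-linear combination of the $\varphi(\gamma_j)$. So \eqref{hecke} is the restriction of an $r\times r$ matrix $A_\Sigma$ whose entries are $\Z$-linear combinations of elements of $\Sigma$, and which does not depend on $V$. It satisfies $A_\Sigma\partial=\partial\sum_ig_i$.

\subsection{Hecke operators away from $p$}\label{Away}
Until the end of $\S\ref{Compact}$, let $\Delta$ be a torsion-free subgroup of finite index in $\SL_2(\Z[1/p])$, and let $\Sigma=\bigsqcup_{i=1}^Dg_i\Delta$ be a subset of $\SL_2(\Q)$ with $\Delta\Sigma=\Sigma$.

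The closure of $\Delta$ has finite index in $\SL_2(\Qp)$, which is generated by divisible subgroups. So $\Delta$ is dense, and we may take the $g_i$ in $I$. The group $\Gamma=\Delta\cap G$ is dense in $G$. It is also torsion-free and of finite index in $\SL_2(\Z)$, so it is free on finitely many generators $\gamma_1,\dots,\gamma_r$. The sets $\Sigma\cap G=\bigsqcup g_i\Gamma$ and $\Sigma\cap I=\bigsqcup g_i(\Delta\cap I)$ define Hecke operators on the cohomology of $\Gamma$ and of $\Delta\cap I$. We denote both by $T$.

\begin{lem}
There is $A\in M_r(\Zp[[G]])$ with the following properties.
\be
\item For every $\Zp[[G]]$-module $V$, the matrix $A$ acts on $\partial V$ as multiplication by $D$, and it induces $T$ on $H^1(\Gamma,V)=V^r/\partial V$.
\item Let $c\in\Omega$ with $c\ne D$, and let $a,b\in\cW$. Then $\xi\in J(A,a+b,c)$ if and only if $T-c$ is bijective on $H^1(\Delta\cap I,\cO_\xi(a,b))$.
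\ee
\end{lem}
\begin{proof}
(a) Since $\Gamma$ is free, every element of $V^r$ is a cocycle. The left ideal of $\Zp[[G]]$ generated by the $\gamma_j-1$ is closed and contains $\gamma-1$ for all $\gamma\in\Gamma$. So it contains $g-1$ for all $g\in G$. Hence $\sum_ig_i-D=h\partial$ for some row vector $h$ over $\Zp[[G]]$. Put $A=A_{\Sigma\cap G}-\partial h$. Then $A\partial=D\partial$, and $A$ agrees with $A_{\Sigma\cap G}$ modulo $\partial V$.

(b) Let $V=\cO_\xi(a,b)$. By (a), $A-c$ is bijective on $(\Ind V)^r$ if and only if $T-c$ is bijective on $H^1(\Gamma,\Ind V)$. By density, $\Gamma/(\Delta\cap I)=G/I$. So Shapiro's lemma identifies this group with $H^1(\Delta\cap I,V)$, through restriction to $\Delta\cap I$ followed by the $I$-linear projection $\Ind V\to V$. Both maps commute with \eqref{hecke}, because the $g_i$ lie in $I$.
\end{proof}

We fix this matrix $A$ until the end of $\S\ref{Compact}$.

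\subsection{The second vertex}\label{Second}
The matrix $w=\mat01p0$ normalises $I$ and interchanges the two ends of the edge fixed by $I$.

\begin{prop}
If $k$ is generic and $c\ne D$, then $J(A,k,c)$ is either empty or equal to $(0,1)$.
\end{prop}
\begin{proof}
The pair $\Delta'=w^{-1}\Delta w$, $\Sigma'=w^{-1}\Sigma w$ also satisfies the assumptions of $\S\ref{Away}$, with the same $D$. Let $A'$ be the corresponding matrix.

For $g=\mat\alpha\beta\gamma\delta\in I$ put $g'=w^{-1}gw=\mat\delta{\gamma/p}{p\beta}\alpha$. The substitution $x\mapsto1/(px)$ is an isometric isomorphism $\iota:\cO_\xi\to\cO_{1-\xi}$ which sends $u_g$ to $v_{g'}$ and $v_g$ to $u_{g'}$. Therefore $\iota\,\pi_{k,0}(g)=\pi_{0,k}(g')\,\iota$, and transport of structure gives an isomorphism
\[H^1(\Delta\cap I,\cO_\xi(k,0))\cong H^1(\Delta'\cap I,\cO_{1-\xi}(0,k))\]
that respects the Hecke operators. By Lemma \ref{Away}(b), $\xi\in J(A,k,c)$ if and only if $1-\xi\in J(A',k,c)$.

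Suppose that $\xi\in J(A,k,c)$. Theorem C for $A$ shows that $J(A,k,c)$ contains $(0,\xi]$, and Theorem C for $A'$ shows that it contains $[\xi,1)$.
\end{proof}

\begin{thm}
If $k$ is generic and $c\in\Omega\setminus\Cp$, then $J(A,k,c)=(0,1)$.
\end{thm}
\begin{proof}
Let $\rho>0$ be the distance from $c$ to $\Cp$. Let $\sigma>1$ be as in Proposition \ref{Step}, and choose $l\ge1$ with $\rho\sigma^l>1$. Enlarge $\Omega$ to the completion of $\Omega(t_1,\dots,t_l)$ for the Gauss norm with $|t_j|=\rho\sigma^j$. By $\S\ref{Periodic}$ this does not affect $J(A,k,c)$. Put $c_0=c$ and $c_j=c+t_j$. Then
\[|c_j-\alpha|=\max(|c-\alpha|,\rho\sigma^j)\quad\text{for all}\quad\alpha\in\Cp\quad\text{and}\quad0\le j\le l.\]
In particular no $c_j$ equals $D$. Since $|c_l|>1$, we have $J(A,k,c_l)=(0,1)$. If $J(A,k,c_j)=(0,1)$ for some $j\ge1$, then $\frac12\in J(A,k,c_{j-1})$ by Proposition \ref{Step}, and so $J(A,k,c_{j-1})=(0,1)$ by the proposition above. The result follows by descending induction.
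\end{proof}

\subsection{Eigenvalues in all weights}\label{Compact}
From now on $V_k$ has coefficients in $\Cp$.

\begin{lem}
Let $k\ge0$ be an integer and let $c$ be an eigenvalue of $T$ on $H^1(\Gamma,V_k)$. Then $J(A,k,c)$ and $J(A,-k-2,c)$ are both empty.
\end{lem}
\begin{proof}
Take $\Omega=\Cp$. By Lemma \ref{Away}(a), $A-c$ is neither surjective nor injective on the finite dimensional space $V_k^r$. By \eqref{trace}, $V_k$ is a submodule of $\Ind\cO_\xi(k,0)$, which gives the first assertion.

For the second it is enough, by \eqref{trace} again, to show that $V_k$ is a quotient of the $\Zp[[I]]$-module $\cO_\xi(-k-2,0)$. For $g\in I$ put $y=xv_g/u_g$. Then $dy/dx=u_g^{-2}$, so $\pi_{-2,0}(g)x^n=y^n\,dy/dx$. The coefficient of $x^{-1}$ in this series is $1$ if $n=-1$ and is $0$ otherwise. Thus the coefficient of $x^{-1}$ is an invariant functional on $\cO_\xi(-2,0)$. Composing it with multiplication gives a continuous invariant pairing between $\cO_\xi(-k-2,0)$ and $V_k\subset\cO_\xi(k,0)$. This pairing maps $\cO_\xi(-k-2,0)$ onto the dual of $V_k$, which is isomorphic to $V_k$.
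\end{proof}

\begin{thm}
The eigenvalues of $T$ on the spaces $H^1(\Gamma,V_k)$, for all $k\ge0$, form a relatively compact subset of $\Cp$.
\end{thm}
\begin{proof}
Suppose not. Then there are $\epsilon>0$ and eigenvalues $c_1,c_2,\dots$, on $H^1(\Gamma,V_{k_i})$ say, with $|c_i-c_j|\ge\epsilon$ for $i\ne j$. By the lemma, $|c_i|\le1$. Fix a non-principal ultrafilter on the set of indices. Limits and the words ``almost all'' refer to this ultrafilter.

The $k_i$ have a limit $k$ in the compact ring $\cW$, and at least one of $k$ and $-k-2$ is generic. Accordingly put $\kappa_i=k_i$ for all $i$, or $\kappa_i=-k_i-2$ for all $i$, so that $\kappa=\lim\kappa_i$ is generic. By the lemma, $J(A,\kappa_i,c_i)$ is empty for every $i$.

The rule $|F|=\lim|F(c_i)|$ defines a multiplicative seminorm on $\Cp[t]$. For $\alpha\in\Cp$ there is at most one $i$ with $|c_i-\alpha|<\epsilon$, so $|t-\alpha|\ge\epsilon$. The seminorm is therefore a norm. Let $\Omega$ be the completion of $\Cp(t)$ for this norm. By Theorem \ref{Second}, $A_\kappa-t$ is invertible on $\cO_{1/2}^d$. Let $C$ be the norm of its inverse.

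By \eqref{approx} and truncation, there are a period $P$ and a $dP\times dP$ matrix $B$ over $\Zp[x^P,x^{-P}]$ with $\|A_\kappa-B\|_{1/2}<1/(2C)$. Then $\det(B-t)$ has a dominant term, and $\|(B-t)^{-1}\|_{1/2}<2C$. By Cramer's rule, these two statements amount to finitely many strict inequalities between constant multiples of absolute values of polynomials in $t$. Hence they remain true with $c_i$ in place of $t$, for almost all $i$. Also $\|A_{\kappa_i}-B\|_{1/2}<1/(2C)$ for almost all $i$. So $\frac12\in J(A,\kappa_i,c_i)$ for almost all $i$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem B}\label{PfB}
There are only finitely many eigenforms of weight one, and we ignore them. For $n\ge1$ let
\[\Sigma_n=\{g\in M_2(\Z):\det g=n,\ g\equiv\mat{*}{*}{0}{1}\bmod N\}.\]
The Eichler--Shimura map \cite[Chapter 8]{Sh} embeds the cusp forms of weight $k+2$ in the first cohomology of $\Gamma_1(N)$ with coefficients in the complex homogeneous polynomials of degree $k$, and it carries $T_n$ to the Hecke operator of $\Sigma_n$. These operators are defined over $\Q$. So if $f$ is an eigenform of weight $k+2$, then some non-zero class in $H^1(\Gamma_1(N),V_k)$ is an eigenvector for the Hecke operator of every $\Sigma_n$, with eigenvalue $a_n(f)$.

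Let $\chi$ be the character of $f$, with $\chi(\ell)=0$ for $\ell\mid N$. Then $a_n(f)$ is a universal polynomial over $\Z$ in the numbers $a_\ell(f)$ and $\chi(\ell)\ell^{k+1}$, for the primes $\ell$ dividing $n$. The latter numbers lie in a fixed compact set. So we may assume that $n=\ell$ is prime.

Suppose first that $\ell\ne p$. Multiplying $N$ by a prime not dividing $6p\ell$ does not change the action of $T_{\ell^2}$ on $f$, so we may assume that $N\ge5$. Then
\[\Delta=\{g\in\SL_2(\Z[1/p]):g\equiv\mat{1}{*}{0}{1}\bmod N\}\]
is torsion-free, because its elements have trace $2$ modulo $N$. Put
\[\Sigma=\ell^{-1}\{g\in M_2(\Z[1/p]):\det g=\ell^2,\ g\equiv\mat{*}{*}{0}{1}\bmod N\}.\]
This set is stable under $\Delta$ on both sides. We have $\Delta\cap G=\Gamma_1(N)$ and $\Sigma\cap G=\ell^{-1}\Sigma_{\ell^2}$. Every coset $g\Delta$ in $\Sigma$ meets $G$ by density, so there are only finitely many of them. Theorem \ref{Compact} now shows that the numbers $\ell^{-k}a_{\ell^2}(f)$ form a relatively compact set. As $\ell^k\in\Zp^\times$, so do the numbers
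\[a_\ell(f)^2=a_{\ell^2}(f)+\chi(\ell)\ell^{k+1},\]
and hence so do their square roots.

For $\ell=p$ we use the standard bound on the number of eigenvalues of small slope; compare \cite{Bu1}. Fix an integer $\nu\ge1$. Let $e$ be the total number of elements of $\Sigma_p$ that occur in the entries of $A_{\Sigma_p}$, counted entry by entry. Each of them has elementary divisors $1,p,\dots,p^k$ on the lattice of polynomials in $V_k$ with coefficients in $\Zp$. So the image of $A_{\Sigma_p}$ modulo $p^{2\nu}$ is generated by at most $2\nu e$ elements, and all but at most $2\nu e$ of its elementary divisors are divisible by $p^{2\nu}$.

Suppose that exactly $s$ eigenvalues of $A_{\Sigma_p}$ on $V_k^r$, counted with multiplicity, have valuation less than $\nu$. The $s$-th elementary symmetric function of all the eigenvalues then has valuation at most $s\nu$. It is a sum of $s\times s$ minors, so its valuation is at least $2\nu(s-2\nu e)$. Hence $s\le4\nu e$. The characteristic polynomial has coefficients in $\Zp$, so $a_p(f)$ either lies in $p^\nu\Zbar$ or has degree at most $4\nu e$ over $\Qp$. There are only finitely many extensions of $\Qp$ of bounded degree. Thus $a_p(f)$ takes finitely many values modulo $p^\nu$, for every $\nu$. \qed

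\subsection{Proof of Theorem A}\label{PfA}
Fix generators $\gamma_1,\dots,\gamma_r$ of $\Gamma_1(N)$. For $n$ prime to $p$ we have $\Sigma_n\subset\GL_2(\Zp)$, so the matrix $A_{\Sigma_n}$ of $\S\ref{Cocycles}$ has an image in the finite ring
\[M_r\big((\Z/p^m\Z)[\GL_2(\Z/p^m\Z)]\big).\]
Choose a finite set $\mathcal N$ of integers prime to $p$ which realises all the images that occur. Suppose that $n$ and $n'$ have the same image. Then, for every $k$, the operator $A_{\Sigma_n}-A_{\Sigma_{n'}}$ on $V_k^r$ is given in the monomial basis by a matrix with entries in $p^m\Z$. Therefore
\[a_n(f)\equiv a_{n'}(f)\pmod{p^m\Zbar}\]
for every eigenform $f$ of weight $k+2\ge2$.

For $n$ prime to $p$ we also have $a_{p^jn}(f)=a_{p^j}(f)a_n(f)$, and $a_{p^j}(f)$ is a universal polynomial over $\Z$ in $a_p(f)$ and $\chi(p)p^{k+1}$. So the whole $q$-expansion of $f$ modulo $p^m\Zbar$ is determined by the classes of $\chi(p)p^{k+1}$, of $a_p(f)$, and of the $a_n(f)$ with $n\in\mathcal N$. The first of these takes finitely many values, and so does each of the others by Theorem B. \qed

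\end{document}
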